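\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\epsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\err}{\mathcal E}
\newcommand{\uv}{\underline v}
\newcommand{\bL}{\bar\Lambda}
\newcommand{\rin}{r_{\mathrm{in}}}
\newcommand{\rout}{r_{\mathrm{out}}}
\DeclareMathOperator{\Var}{Var}

\title{Oil and water: scaling limit and sharp fluctuations\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

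\begin{document}
\maketitle

\begin{abstract}
In the oil and water model, $n$ particles of each of two types start at the origin of $\Z^d$, and a site holding both types sends one of each to independent random neighbors. We prove that the odometer has a deterministic scaling limit in every dimension, as conjectured by Candellero, Ganguly, Hoffman and Levine. For $d\ge2$ the sites that fire form a ball of radius proportional to $n^{1/(d+2)}$, up to an error of exact order $\log n$. For $d=1$ the odometer and the extreme particles have Gaussian fluctuations, of orders $n^{7/6}$ and $n^{1/6}$, with explicit covariances.
\end{abstract}

\section{Introduction and Main Results}

Place $n$ \emph{oil} and $n$ \emph{water} particles at the origin of $\Z^d$. A site holding both types may \textbf{fire}: one oil and one water particle then leave it, for independent uniformly chosen neighbors. The process ends when the two types are separated. How often does each site fire, and how far do the particles spread?

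\begin{definition}
The \textbf{odometer} $u(x)$ is the number of firings at $x$ during the whole process. It does not depend on the order of the firings (Lemma~\ref{l.lap}).
\end{definition}

Candellero, Ganguly, Hoffman and Levine \cite{CGHL} proved for $d=1$ that $\max u$ has order $n^{4/3}$, and that all but $o(n)$ particles stay within distance $n^{1/3+\e}$. They left four problems open: the existence of a scaling limit for $u$, its analogue in higher dimensions, the location of the rightmost particle, and the order of the variance of $u$. We solve all four.

Let $w$ be the nonnegative, integrable, compactly supported solution on $\R^d$ of
\begin{equation}\label{e.pde}
\Delta w=\kappa\sqrt w-2d\,\delta_0,\qquad \kappa=\sqrt{2d(2d-1)/\pi}.
\end{equation}
It is unique and radial, and it is positive exactly on a ball, whose radius we call $r_d$ (Lemma~\ref{l.profile}). Throughout the paper
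\[
R=r_d\,n^{1/(d+2)}.
\]
For $d=1$ we have $r_1=(18\pi)^{1/3}$ and $w(\xi)=\frac1{72\pi}(r_1-|\xi|)_+^4$. Our first result is the scaling limit.

\begin{theorem}\label{t.limit}
For each $d\ge1$ there is $\e>0$ such that, for large $n$, with probability at least $1-e^{-n^\e}$,
\[
\Big|\frac{u(x)}{n^{4/(d+2)}}-w\Big(\frac{x}{n^{1/(d+2)}}\Big)\Big|\le n^{-\e}\Big(1+w\Big(\frac{x}{n^{1/(d+2)}}\Big)\Big)
\]
for all $x\in\Z$ if $d=1$, and for all $x\in\Z^d$ with $|x|\ge n^\e$ if $d\ge2$.
\end{theorem}

For $d=1$ this proves \cite[Conjecture 1.3]{CGHL}; the statement about $\E u$ made there follows using Lemma~\ref{l.tau}. In particular $\max u\sim\frac14(18\pi)^{1/3}n^{4/3}$. For $d\ge2$, the Borel--Cantelli lemma gives the almost sure convergence predicted in \cite[Conjecture 7.1]{CGHL}. The constants in that conjecture have to be corrected to those of \eqref{e.pde}.

The next result is a shape theorem with the optimal order of error. Put
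\[
\rin=\min\{|x|:u(x)=0\},\qquad \rout=\max\{|x|:u(x)>0\}.
\]
No particle ever leaves the ball of radius $\rout+1$.

\begin{theorem}\label{t.shape}
Let $d\ge2$ and $\gamma>0$. There are $c,C>0$ such that, for large $n$, with probability at least $1-n^{-\gamma}$,
\begin{itemize}
\item[i.] $\rin\ge R-C\log n$ and $\rout\le R+C\log n$;
\item[ii.] $\rout-\rin\ge c\log n$;
\item[iii.] if $d\ge3$, then $\rin\ge R-C(\log n)^{1/3}$.
\end{itemize}
\end{theorem}

On the line the fluctuations are larger, and we identify their law. For $\xi,\xi'\in(-1,1)$ set
\[
F(\xi)=\begin{cases}(1-\xi)^3,&\xi\ge0,\\ \frac65(1+\xi)^{-2}-\frac15(1+\xi)^3,&\xi\le0,\end{cases}
\qquad
\cG(\xi,\xi')=\tfrac16F(\xi\vee\xi')\,F(-(\xi\wedge\xi')).
\]
Thus $\cG$ is the Green function of $-\partial_\xi^2+6(1-|\xi|)^{-2}$. Let $\sigma^2=\frac43-\frac{6-2\sqrt3}{\pi}\approx0.526$.

\begin{theorem}\label{t.clt}
Let $d=1$, so that $R=(18\pi n)^{1/3}$.
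\begin{itemize}
\item[i.] Jointly for any finitely many $\xi\in(-1,1)$,
\[
\frac{u(\lfloor\xi R\rfloor)-\frac{R^4}{72\pi}(1-|\xi|)^4}{R^{7/2}}\ \xrightarrow{\ d\ }\ \frac{\sigma}{\sqrt{72\pi}}\int_{-1}^1\cG(\xi,\xi')(1-|\xi'|)^2\,dB(\xi'),
\]
where $B$ is a Brownian motion. First and second moments converge as well. In particular $n^{-7/3}\Var u(\lfloor\xi R\rfloor)$ has a finite positive limit.
\item[ii.] Let $R^+$ and $-R^-$ be the final positions of the rightmost and leftmost particles. Then
\[
\frac{(R^+-R,\ R^--R)}{\sqrt R}\ \xrightarrow{\ d\ }\ N\left(0,\ \frac{\pi\sigma^2}{22}\begin{pmatrix}4&1\\1&4\end{pmatrix}\right).
\]
\end{itemize}
\end{theorem}

\subsection{Earlier work and related models}

Bond and Levine \cite{BL} proposed oil and water as an abelian network with more than one particle type. Besides the bounds quoted above, \cite{CGHL} derived the one-dimensional profile $w$ under the assumption that a limit exists, and predicted the exponents $7/6$ and $1/(d+2)$. Candellero, Stauffer and Taggi \cite{CST} later proved that the model fixates at every density on infinite vertex-transitive graphs. We know of no improvement on \cite{CGHL} for a point source, and of no earlier shape theorem in any dimension.

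Theorem~\ref{t.shape} is the counterpart of the shape theorem for internal DLA \cite{LBG} and of its logarithmic refinements \cite{AG,JLS}. Gaussian boundary fluctuations were recently proved for a one-type stochastic sandpile on $\Z$ \cite{BKU}. In those models a site retains a bounded number of particles. Here it retains about $\sqrt{u(x)}$ particles, and this number is neither concentrated nor monotone in the odometer.

\subsection{Main ideas behind the proofs}

Oil--water pairs are lost, on average, only by firing next to a site with equal numbers of oil and water particles. This observation is central in \cite{CGHL} and \cite{CST}. We use it one site at a time, writing
\[
\Delta u(x)+2dn\one_0(x)=\Lambda_x\Big(\sum_{y\sim x}u(y)\Big)+M(x).
\]
Here $\Lambda_x$ is a multiple of the local time at zero of a lazy random walk, and $M(x)$ is the final value of a martingale. Unlike the number of retained particles, $\Lambda_x$ is \emph{monotone}. So when we compare $u$ with a barrier, we may evaluate $\Lambda_x$ at a deterministic time, which removes its dependence on $u$. The remaining noise is as large as the main term at each site, but it has mean zero. We absorb it into a small random correction of the barrier, in the spirit of the perturbed test function method \cite{Ev}.

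This comparison gives Theorem~\ref{t.limit}. Two further steps give the sharp results. In dimensions one and two we linearize the equation around the limit profile. Outside the ball, we rule out long tentacles by a renormalization of the kind used in subcritical percolation.

\subsection{Outline}

Sections~\ref{s.def} and~\ref{s.prelim} define the model and collect basic estimates. Section~\ref{s.comp} proves the comparison principle, and Section~\ref{s.limit} deduces Theorem~\ref{t.limit}. Section~\ref{s.ext} treats the outer region and Section~\ref{s.lin} the linearization. Theorems~\ref{t.shape} and~\ref{t.clt} are proved in Sections~\ref{s.shape} and~\ref{s.clt}. Section~\ref{s.open} lists open questions. Three deterministic lemmas are proved in the appendix.

\section{Rigorous definition of the model}\label{s.def}

Put $p=1/(2d)$. The \emph{stacks} $(X^x_k,Y^x_k)_{x\in\Z^d,k\ge1}$ are independent uniform unit vectors of $\Z^d$. The $k$th firing at $x$ moves an oil particle to $x+X_k^x$ and a water particle to $x+Y_k^x$. For $f:\Z^d\to\N$ let
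\[
O_x(f)=\sum_{y\sim x}\#\{k\le f(y):y+X^y_k=x\}.
\]
Define $W_x(f)$ in the same way from $Y$, and put $I_x(f)=\min(O_x(f),W_x(f))$. For real functions $f$ write
\[
N_x(f)=\sum_{y\sim x}f(y),\qquad Pf(x)=\frac{N_x(f)}{2d},\qquad \Delta f(x)=N_x(f)-2df(x).
\]
From now on $\Delta$ is this lattice Laplacian, and $\Delta_{\R^d}$ is the continuum one.

A \emph{run} is a sequence of firings in which each site is chosen as a function of the instructions already used. Let $f_t$ be its odometer after $t$ steps. Firing $x$ at the next step is \emph{legal} if $f_t(x)<n\one_0(x)+I_x(f_t)$, that is, if $x$ holds a pair. Runs may contain illegal firings. We always prolong a finite run by firing every site infinitely often in a fixed order.

\subsection{Least action principle and abelian property}

Legal runs terminate almost surely, by Lemma~\ref{l.tau} below. We use the following form of the least action principle of \cite{BL}.

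\begin{lemma}\label{l.lap}
If $f\ge n\one_0+I(f)$, then legal firings preserve the inequality $f_t\le f$. Consequently all maximal legal runs have the same odometer $u$. It is the least such $f$, and $u=n\one_0+I(u)$.
\end{lemma}

\begin{proof}
If $f_t\le f$ and firing $x$ is legal, then $f_t(x)<n\one_0(x)+I_x(f_t)\le f(x)$, because $I_x$ is monotone. The final odometer of a maximal legal run satisfies $f=n\one_0+I(f)$, and the other claims follow.
\end{proof}

\subsection{Notation and constant convention}

Constants $c,C>0$ may change between occurrences. They depend only on $d$, and on $\gamma$ where it appears. We write $a\asymp b$ for $cb\le a\le Cb$, and we always take $n$ large. The sets $B(x,r)$ and $Q(x,r)$ are the closed Euclidean and $\ell^\infty$ balls in $\Z^d$, and $B_r=B(0,r)$. For $D\subset\Z^d$, let $\partial D$ be the outer vertex boundary and $\bar D=D\cup\partial D$. A variable $Z$ is \emph{$a$-subgaussian} if $\P(|Z|>ta)\le2e^{-t^2}$ for all $t>0$. Finally,
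\[
\alpha=\tfrac12\min(d,3).
\]

\section{Preliminary bounds}\label{s.prelim}

\subsection{The stopping time}

\begin{lemma}\label{l.tau}
The length $\tau$ of a maximal legal run satisfies $\P(\tau>4n^2k)\le2^{-k}$ for all $k\in\N$. In particular, with probability at least $1-2^{-\lfloor n/4\rfloor}$ we have $\tau\le n^3$, and then $u=0$ outside $B_{n^3}$.
\end{lemma}

\begin{proof}
During a legal run $\sum_x(O_x-W_x)^2\le2n^2$, since there are $n$ particles of each type. A firing changes the vector $(O_x-W_x)_x$ by an increment of conditional mean zero and mean square norm $2(1-p)\ge1$. Hence, from any reachable state, the expected remaining time is at most $2n^2$. Apply Markov's inequality $k$ times.
\end{proof}

\subsection{Returns and martingales}

Fix a run. Let $S^x_j$ be the value of $O_x-W_x$ after $j$ firings among the neighbors of $x$. For real $b\ge0$ define
\[
\Lambda_x(b)=(1-p)\int_0^b\one\{S^x_{\lfloor r\rfloor}=0\}\,dr,\qquad
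\lambda(b)=\E\Lambda_x(b),\qquad \bL_x(b)=\Lambda_x(b)-\lambda(b).
\]
Both $\Lambda_x(b)$ and $b-\Lambda_x(b)$ are nondecreasing in $b$. Hence, for all $N,b\ge0$,
\begin{equation}\label{e.mono}
\min(N,b)-\Lambda_x(b)\le N-\Lambda_x(N)\le\max(N,b)-\Lambda_x(b).
\end{equation}
Part (ii) of the next lemma is the merged stack argument of \cite{CGHL}.

\begin{lemma}\label{l.dec}
\begin{itemize}
\item[(i)] We have
\begin{equation}\label{e.dec}
2d\,I_x(f_t)=N_x(f_t)-\Lambda_x(N_x(f_t))-M_t(x),
\end{equation}
where $M_t(x)$ is a martingale started at $0$. It moves only when a neighbor of $x$ fires, and then by at most $2d$.
\item[(ii)] For $x$ in a fixed coset of $3\Z^d$, the $S^x$ are independent random walks. Their steps equal $\pm1$ with probability $p(1-p)$ each, and $0$ otherwise.
\item[(iii)] We have $\lambda(2dz)=\kappa\sqrt z+O(1)$ for $z\ge0$. The increment $\Lambda_x(b+k)-\Lambda_x(b)$ is $C\sqrt k$-subgaussian. For $b,k\ge1$ its mean is at most $Ckb^{-1/2}$ and its second moment is at most $Ck^{3/2}b^{-1/2}$.
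\end{itemize}
\end{lemma}

\begin{proof}
(i) When a neighbor of $x$ fires, $I_x$ increases by one with conditional probability $p$ if $O_x\ne W_x$, and $p^2$ if $O_x=W_x$. So $2dI_x$ has drift $1-(1-p)\one\{O_x=W_x\}$.

(ii) Each firing advances at most one of these walks. Which one is known beforehand, and the step has the stated conditional law. Prescribe values for finitely many steps. Over those revealed by time $t$, take the product of the indicator of the prescribed value divided by its probability. This is a bounded martingale, so its limit has mean one, which is the assertion.

(iii) The local limit theorem gives $\P(S^x_j=0)=(4\pi p(1-p)j)^{-1/2}+O(j^{-3/2})$. Summing over $j$ gives both statements about means. The second moment follows from $\P(S^x_i=S^x_j=0)=\P(S^x_i=0)\P(S^x_{j-i}=0)$ for $i\le j$. Finally, $S_j^x$ and $d|S^x_j|-\Lambda_x(j)$ are martingales with bounded increments, so Azuma's inequality gives the subgaussian bound.
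\end{proof}

\begin{lemma}\label{l.conc}
Let $\beta,b,U$ be deterministic functions, with $\beta$ finitely supported, and let $T_0\le T$ be stopping times. Suppose that $0\le b(x)\le U(x)$ and $N_x(f_T)-N_x(f_{T_0})\le U(x)$ on the support of $\beta$. Then
\[
\sum_x\beta(x)\bL_x(b(x))\qquad\text{and}\qquad\sum_x\beta(x)\big(M_T(x)-M_{T_0}(x)\big)
\]
are $C(\sum_x\beta(x)^2U(x))^{1/2}$-subgaussian.
\end{lemma}

\begin{proof}
Split the first sum into $3^d$ sums of independent centered subgaussian variables. In the second, a firing at $y$ produces an increment whose square is at most $C\sum_{x\sim y}\beta(x)^2$. These bounds are predictable and add up to at most $C\sum\beta^2U$, so the Azuma--Hoeffding inequality applies.
\end{proof}

\section{A comparison principle}\label{s.comp}

\subsection{A local inverse of the Laplacian}

Let $g$ be the radial fundamental solution of $-\Delta_{\R^d}$; it is $-|x|/2$ for $d=1$ and $-\frac1{2\pi}\log|x|$ for $d=2$. We use two standard facts. First, there is $G:\Z^d\to\R$, positive if $d\ge3$ and equal to $g$ if $d=1$, such that
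\begin{equation}\label{e.green}
-\Delta G=\one_0,\qquad G(x)=g(x)+O(|x|^{-d})
\end{equation}
\cite[Theorems 4.3.1 and 4.4.4]{LL}. Second, for any function $f$, any $y\sim x$ and $r\ge2$, we have the interior estimate \cite{Br}
\begin{equation}\label{e.grad}
|f(x)-f(y)|\le Cr^{-1}\max_{B(x,r)}|f|+Cr\max_{B(x,r)}|\Delta f|.
\end{equation}

Fix a smooth cutoff $\eta:\R^d\to[0,1]$, equal to $1$ for $|z|\le\frac1{20}$ and to $0$ for $|z|\ge\frac1{10}$. Put $\Gamma_s(z)=\eta(z/s)(G(z)-g(s))$ for $s\ge100$, and $\Gamma_s=0$ for $1\le s<100$. Let $\mu_s=\one_0+\Delta\Gamma_s$. Both kernels are supported in $B_{s/8}$, and \eqref{e.green} gives
\[
|\mu_s|\le Cs^{-d},\qquad|\Gamma_s|\le C\bar g_s,\qquad\text{where }\ 
\bar g_s(z)=\one\{|z|\le s\}\cdot\begin{cases}s,&d=1,\\ \log\frac{2s}{1+|z|},&d=2,\\(1+|z|)^{2-d},&d\ge3.\end{cases}
\]

\begin{definition}\label{d.gauge}
A \emph{gauge} is a pair of functions $(s,\omega)$ on $\Z^d$ of one of two kinds. Either $s\ge1$ is constant and $\omega=1$, or, for some $\rho\ge s_0\ge1$,
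\[
s=\max(s_0,h),\qquad\omega=1+\rho^{d-2}\bar g_\rho,\qquad\text{where }h(x)=(\rho-|x|)_+.
\]
We put $U=s^4\omega$.
\end{definition}

The function $U$ will be the local size of the odometer, with $\omega$ accounting for the singularity at the origin. In any gauge $s$ is $1$-Lipschitz. The average of $\omega$ over $B(x,r)$ is at most $C\omega(x)$ for every $r$, and at most $C$ for $r=s(x)$. In particular $U$ has comparable values at neighboring sites.

For a finitely supported function $Z$ define
\[
\Gamma Z(x)=\sum_y\Gamma_{s(y)}(x-y)Z(y),\qquad \mu Z(x)=\sum_y\mu_{s(y)}(x-y)Z(y).
\]
Then
\begin{equation}\label{e.inv}
-\Delta\Gamma Z=Z-\mu Z.
\end{equation}
Only sites $y\in B(x,s(x)/7)$ contribute to these sums. The function $\bar g_s^2$ is radially nonincreasing, hence a positive combination of indicators of balls, and its sum is at most $Cs^{4-2\alpha}$. The averaging properties of $\omega$ therefore give
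\begin{equation}\label{e.l2}
\sum_y\Gamma_{s(y)}(x-y)^2U(y)\le Cs(x)^{8-2\alpha}\omega(x),\qquad
\sum_y\mu_{s(y)}(x-y)^2U(y)\le Cs(x)^{4-2\alpha}.
\end{equation}

\subsection{Comparison with a barrier}

Given a gauge and a parameter $L$, put
\[
\delta=Ls^{4-\alpha}\sqrt\omega,\qquad\theta=Ls^{2-\alpha}.
\]
In the next proposition any $n\ge0$ is allowed.

\begin{prop}\label{p.comp}
There is $L_0$ such that the following holds for $L\ge L_0$ and $A\ge1$. Let $D$ be finite, and let $\varphi$ be deterministic with $\varphi+\delta\le AU$ on $\bar D$. Consider a run whose firings in $D$ are legal up to a finite stopping time $T$, and put $f=f_T$. Outside an event of probability at most $C|\bar D|e^{-cL^2/A}$, both implications below hold.
\begin{itemize}
\item[(i)] Suppose that $f\le\varphi-\delta$ on $\partial D$, and
\begin{equation}\label{e.super}
\Delta\varphi+2dn\one_0\le\kappa\sqrt{(P(\varphi-\delta))_+}-2\theta\quad\text{on }D.
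\end{equation}
Then $f\le\varphi+\delta$ on $D$.
\item[(ii)] Suppose that $f\ge\varphi+\delta$ on $\partial D$, that $f\le AU$ on $\bar D$, that no legal firing remains in $D$, and
\begin{equation}\label{e.sub}
\Delta\varphi+2dn\one_0\ge\kappa\sqrt{(P(\varphi+\delta))_+}+2\theta\quad\text{on }D\cap\{\varphi+\delta>0\}.
\end{equation}
Then $f\ge\varphi-\delta$ on $D$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $T'$ be the minimum of $T$ and the first time at which $f_t>\varphi+\delta$ somewhere in $\bar D$. Then $f_{T'}\le AU+1$ on $\bar D$. Put
\[
b(x)=(N_x(\varphi-\delta))_+,\qquad Z(x)=\one_D(x)\big(\bL_x(b(x))+M_{T'}(x)\big),\qquad\Phi=\varphi-\Gamma Z.
\]
By Lemma~\ref{l.conc} and \eqref{e.l2}, outside an event of the stated probability we have $|\Gamma Z|\le\delta$ and $|\mu Z|\le\theta$ on $\bar D$. Since $\theta\ge L_0$, it follows from \eqref{e.inv}, \eqref{e.super} and Lemma~\ref{l.dec}(iii) that
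\begin{equation}\label{e.strict}
\Delta\Phi(x)+2dn\one_0(x)<\Lambda_x(b(x))+M_{T'}(x)\qquad(x\in D).
\end{equation}

Suppose that $m=\max_{\bar D}(f_{T'}-\Phi)$ is positive. It is then attained at some $x\in D$. Both $N_x(f_{T'})$ and $b(x)$ are at most $N_x(\Phi)+2dm$. Legality, \eqref{e.dec} and \eqref{e.mono} give
\begin{align*}
2d(\Phi(x)+m)&\le 2dn\one_0(x)+2dI_x(f_{T'})\\
&\le2dn\one_0(x)+N_x(\Phi)+2dm-\Lambda_x(b(x))-M_{T'}(x).
\end{align*}
This contradicts \eqref{e.strict}. So $f_{T'}\le\Phi\le\varphi+\delta$ on $\bar D$, which forces $T'=T$.

(ii) Now let $T'$ be the minimum of $T$ and the first time at which $f_t>AU$ somewhere in $\bar D$. Put $b(x)=(N_x(\varphi+\delta))_+$ and define $Z$ and $\Phi$ as before. The same estimates give the strict reverse of \eqref{e.strict} on $D\cap\{\varphi+\delta>0\}$. Under the hypotheses of (ii) we have $T'=T$.

Suppose that $m=\max_{\bar D}(\Phi-f)$ is positive. It is attained at some $x\in D$, and $\varphi(x)+\delta(x)\ge\Phi(x)>0$. Both $N_x(f)$ and $b(x)$ are at least $N_x(\Phi)-2dm$. As $x$ cannot fire legally,
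\[
2d(\Phi(x)-m)\ge2dn\one_0(x)+N_x(\Phi)-2dm-\Lambda_x(b(x))-M_T(x),
\]
which is again a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t.limit} (Scaling limit)}\label{s.limit}

\subsection{The limit profile}

We need three deterministic lemmas, whose proofs are deferred to Appendix~\ref{s.app}. Radial functions are also regarded as functions of the radius.

\begin{lemma}\label{l.profile}
There are $\mathfrak m>0$ and a radial function $w_1$, positive for $r<1$ and zero for $r\ge1$, with $\Delta_{\R^d}w_1=\kappa\sqrt{w_1}-\mathfrak m\delta_0$. On $[\frac18,1)$ it satisfies
\[
w_1\asymp(1-r)^4,\qquad -w_1'\asymp(1-r)^3,\qquad (w_1')^2\ge\tfrac43\kappa w_1^{3/2},
\]
and $|w_1^{(k)}|\le C(1-r)^{4-k}$ for $k\le4$. The function $w_\rho(x)=\rho^4w_1(x/\rho)$ is the only nonnegative, integrable, compactly supported solution with $\mathfrak m$ replaced by $\mathfrak m\rho^{d+2}$.
\end{lemma}

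Thus $\mathfrak mR^{d+2}=2dn$ and $w_R(x)=n^{4/(d+2)}w(x/n^{1/(d+2)})$. In the next two lemmas $\rho$ is large, and $h,\omega$ are as in Definition~\ref{d.gauge}. The first adapts $w_\rho$ to the lattice near the origin.

\begin{lemma}\label{l.lattice}
There is $v=v_\rho:\Z^d\to[0,\infty)$ with $v=w_\rho$ for $|x|\ge\rho/2$, such that everywhere
\[
v\asymp h^4\omega,\qquad\big|\Delta v+\mathfrak m\rho^{d+2}\one_0-\kappa\sqrt{Pv}\big|\le C(1+h)^{1/2}.
\]
Moreover $|v-w_\rho|\le C\rho^2$ if $d=1$, and $|v-w_\rho|\le C(|x|^{-2}+\rho^{-1})w_\rho$ for $x\ne0$ if $d\ge2$.
\end{lemma}

The second provides supersolutions of the linearized equation. Where $h>0$, put
\[
V=\frac{\kappa}{2\sqrt{Pv}}.
\]

\begin{lemma}\label{l.psi}
For $2\le a<3$ there is a function $\psi_a\asymp h^a$ such that $\Delta\psi_a\le C(1+h)^{a-2}$ everywhere, and
\[
\Delta\psi_a\le V\min(\psi_a,P\psi_a)-c(3-a)h^{a-2}\qquad\text{where }h\ge C/(3-a).
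\]
The constants do not depend on $a$.
\end{lemma}

\subsection{Upper and lower barriers}

Define
\[
\Sigma(L,H)=\begin{cases}LH^{1-\alpha}\log^2H,&d\le2,\\ L^{2/3},&d\ge3.\end{cases}
\]
This bounds the uncertainty in the radius produced by a layer of thickness $H$. Part (ii) below will let us restart the comparison close to the boundary.

\begin{prop}\label{p.bar}
There is $C_1$ such that the following holds whenever $L,H\ge C_1$ and $C_1\Sigma(L,H)\le s_0\le R/8$. Each assertion fails with probability at most $n^Ce^{-cL^2}$.
\begin{itemize}
\item[(i)] If $H=R$, then $|u-v_R|\le Cs_0s^3\sqrt\omega$ on $\Z^d$, in the gauge with parameters $R,s_0$.
\item[(ii)] Let $H\le R/8$, $3R/4\le r\le R$ and
\[
r+2s_0\le\rho_-\le\rho_+\le\min(\rho_-+s_0,\ r+H-1).
\]
Let $D=\{|x|>r\}$ if $d\ge2$, and $D=\{x>r\}$ if $d=1$. If $w_{\rho_-}\le u\le w_{\rho_+}$ on $\partial D$, then
\[
w_{\rho_-}-Cs_0s^3\le u\le w_{\rho_+}+Cs_0s^3\quad\text{on }D,\qquad\text{where }s=\max(s_0,\rho_+-|x|).
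\]
\end{itemize}
\end{prop}

\begin{proof}
In case (i) put $\rho_\pm=R$ and $D=\Z^d$. Since $L^2\le R^3\le Cn$, Lemma~\ref{l.tau} allows us to replace $D$ by $D\cap B_{n^4}$ and to assume that $u=0$ on the new part of the boundary.

Let $\e=1/\log H$ if $d\le2$ and $\e=1/2$ if $d\ge3$. Put $a=3-\e$ and $E=\e s_0^{4-a}/C_2$, where $C_2$ is a large constant, and take $C_1=4C_2^2$. Our barriers are
\[
\varphi^\pm=v\pm(E\psi_a+C_0s_0^4),
\]
where $v$, $\psi_a$ and the gauge are formed with radius $\rho_\pm$. On $\bar D$ we have $s_0\le s\le H$. For $d\le2$ this gives $s^a\ge s^3/e$. In all dimensions, the choice of parameters now yields
\begin{equation}\label{e.par}
Es^a\le\frac{\e s^4}{C_2},\qquad\theta\le\frac{\e Es^{a-2}}{C_2},\qquad\delta\le\frac{\e Es^a\sqrt\omega}{C_2},\qquad s_0\ge\frac{C_2}{\e}.
\end{equation}
We check \eqref{e.super} for $\varphi^+$ and \eqref{e.sub} for $\varphi^-$.

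\emph{Sites with $h<s_0$.} Here $\omega\le C$, $v\le Cs_0^4$ and $\Delta\varphi^+\le Cs_0^2$. On the other hand $P(\varphi^+-\delta)\ge(C_0-C)s_0^4$. So \eqref{e.super} holds if $C_0$ is large. Also $\varphi^-+\delta\le0$, so \eqref{e.sub} requires nothing here.

\emph{Sites with $h\ge s_0$.} Here $Pv\asymp s^4\omega$. By \eqref{e.par}, the quantity $z=P(E\psi_a-\delta)$ satisfies $|z|\le Pv/2$. Taylor's formula gives
\[
\kappa\sqrt{Pv\pm z}=\kappa\sqrt{Pv}\pm EVP\psi_a+O(\theta+E^2s^{2a-6}).
\]
Since $s^{1/2}\le\theta$, Lemma~\ref{l.lattice} gives
\[
\Delta\varphi^\pm+2dn\one_0=\kappa\sqrt{Pv}\pm E\Delta\psi_a+O(\theta).
\]
By Lemma~\ref{l.psi}, $E(VP\psi_a-\Delta\psi_a)\ge c\e Es^{a-2}$. By \eqref{e.par}, all the error terms, and $2\theta$ as well, are $O(\e Es^{a-2}/C_2)$. The constant $C_0s_0^4$ in $\varphi^\pm$ only helps. So both inequalities hold if $C_2$ is large.

The boundary conditions hold on the outer boundary, where $u=0$ and $h=0$. They hold on the inner boundary in case (ii), because there $\omega\le C$ and hence $\delta\le E\psi_a$. Proposition~\ref{p.comp}(i) now gives $u\le\varphi^++\delta\le CU$. The gauges for $\rho_+$ and $\rho_-$ are comparable on $\bar D$, as $\rho_+-\rho_-\le s_0$. So Proposition~\ref{p.comp}(ii) applies and gives $u\ge\varphi^--\delta$. Finally, $E\psi_a+C_0s_0^4+\delta\le Cs_0s^3\sqrt\omega$.
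\end{proof}

\begin{proof}[Proof of Theorem \ref{t.limit}]
Apply Proposition~\ref{p.bar}(i) with $L=R^{1/10}$ and $s_0=R^{7/10}$. With probability at least $1-n^Ce^{-cR^{1/5}}$,
\[
|u-v_R|\le CR^{-3/10}(R^4+v_R)\quad\text{on }\Z^d.
\]
The last sentence of Lemma~\ref{l.lattice} completes the proof.
\end{proof}

\section{Extinction away from the source}\label{s.ext}

Proposition~\ref{p.bar} shows that $u$ is small outside $B_R$. We now prepare to show that it vanishes.

Let $D$ be finite and $m\ge1$. Start with no particles, and fire each site of $\partial D$ exactly $\lfloor m\rfloor$ times. Then perform legal firings in $D$ for as long as possible, allowing at most $\lfloor m\rfloor$ at each site. Call the resulting odometer $u^{D,m}$. It depends only on the stacks in $\bar D$, and on $D$ it satisfies $u^{D,m}=\min(\lfloor m\rfloor,I(u^{D,m}))$. The induction in Lemma~\ref{l.lap} gives the following property, which we use repeatedly.

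\medskip\noindent\textbf{Domination.} \emph{Let $f$ be the odometer of a sequence of firings with no initial particles in $D$ and no illegal firings in $D$. If $f\le m$ on $\bar D$, then $f\le u^{D,m}$ on $\bar D$.}

\begin{lemma}\label{l.ext}
There are constants $A,\ell_0$ such that, for $\ell_0\le k\le\ell$ and $Q=Q(x,A\ell)$,
\begin{itemize}
\item[(i)] $\P\big(u^{Q,\ell^4}>k^4\text{ somewhere in }Q(x,2\ell)\big)\le C\ell^de^{-ck^{2\alpha}}$;
\item[(ii)] $\P\big(u^{Q,\ell^4}(x)>0\big)\le e^{-\ell^c}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply Proposition~\ref{p.comp}(i) on $D=Q(x,A_0\ell)$, with $n=0$, the constant gauge $s=\ell$, and
\[
L=\frac{\ell^\alpha}{64},\qquad\varphi(y)=\frac{\ell^4}{32}+\frac{\ell^2|y-x|^2}{A_0^2}.
\]
Then $\delta=\ell^4/64$, $\theta=\ell^2/64$, and $\varphi-\delta\ge\ell^4$ on $\partial D$. Inequality \eqref{e.super} holds once $2d/A_0^2\le\kappa/8-1/32$, which is true for large $A_0$. Hence
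\[
\P\big(u^{Q(x,A_0\ell),\ell^4}(x)>(\ell/2)^4\big)\le Ce^{-c\ell^{2\alpha}}.
\]
Use this bound and domination successively at the scales $\ell_j=2^{-j}\ell>k$, at all sites of a cube whose radius shrinks by $A_0\ell_j+2$ at step $j$. The total loss of radius is $O(\ell)$, so (i) follows for large $A$ by a union bound.

(ii) Let $m=\ell^{1/2}$, $D=Q(x,\ell)$ and $f=u^{D,m}$. By (i) with $k=\ell^{1/8}$ and domination, it suffices to bound $\P(f(x)>0)$. Take expectations in \eqref{e.dec} and use $f\le I(f)$ on $D$. A site of $D$ can fire only after one of its neighbors has, and $\Lambda_y(1)\ge\frac12$. So for $y\in D$,
\[
\Delta\E f(y)\ge\E\Lambda_y(N_y(f))\ge\tfrac12\P(f(y)>0)\ge\frac{\E f(y)}{2m}.
\]
Thus $\E f\le(1+\frac1{4dm})^{-1}P\E f$ on $D$. Iterating $\lfloor\ell\rfloor$ times gives $\E f(x)\le me^{-c\sqrt\ell}$.
\end{proof}

For Theorem~\ref{t.shape} we need a true exponential rate. Say that a function \emph{crosses} a cube if it is positive along a nearest-neighbor path in the cube that joins two opposite faces. For an integer $r$ let
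\[
D_r=[-r^{0.9},r+r^{0.9}]^d\cap\Z^d,\qquad q(r)=\P\big(u^{D_r,r^3}\text{ crosses }[0,r]^d\big).
\]

\begin{prop}\label{p.exp}
Let $d\ge2$. There are positive integers $r_j$ with $2r_j\le r_{j+1}\le3r_j$ and $q(r_j)\le e^{-cr_j}$.
\end{prop}

\begin{proof}
Let $r$ be large, $r'=2r+2\lceil r^{0.9}\rceil+4$ and $f=u^{D_{r'},(r')^3}$. The cube $[-r^{0.9}-1,r'+r^{0.9}+1]^d$ is at distance at least $cr^{0.9}$ from the complement of $D_{r'}$. Apply Lemma~\ref{l.ext}(i) at each of its sites, with $\ell=(r')^{3/4}$ and $k=r^{3/4}$. Since $2\alpha\ge2$, we get $f\le r^3$ on this cube, except with probability $e^{-r^{1.4}}$.

Suppose that $f$ also crosses $[0,r']^d$, say in direction $i$. Follow the path from each of its ends until its $\ell^\infty$ diameter first equals $r$. This shows that $f$ crosses two subcubes of side $r$, one in $\{x_i\le r\}$ and one in $\{x_i\ge r'-r\}$. The corresponding translates of $\bar D_r$ are disjoint, and $f\le r^3$ on them. Domination and independence give
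\[
q(r')\le Cr^{2d}q(r)^2+e^{-r^{1.4}}.
\]

Start from a large $r_0$, and put $r_{j+1}=r_j'$ and $y_j=r_j^{2d+1}q(r_j)$. Then $y_{j+1}\le\frac12y_j^2+\frac12e^{-2r_j}$. Lemma~\ref{l.ext}(ii) with $\ell=r_0^{3/4}$ gives $y_0\le e^{-1}$. By induction $y_j\le e^{-2^j}$. Finally $r_j\le C2^j$, because $r_{j+1}/(2r_j)=1+O(2^{-j/10})$.
\end{proof}

\section{Linearization in dimensions one and two}\label{s.lin}

Let $d\le2$. We write $X\lesssim Y$ for $X\le Y\log^Cn$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-k})$ for every $k$. Such bounds will be uniform in all parameters, so we may intersect polynomially many of these events.

Let $v=v_R$ and $K=R^{1-\alpha}\log^4n$. We use the gauge $s=\max(K,h)$ of radius $R$, in which $\omega\le C\log n$. Proposition~\ref{p.bar}(i), with $L=\log n$ and $s_0=C_1\Sigma(L,R)$, shows that w.o.p.
\begin{equation}\label{e.apriori}
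|u-v|\le Ks^3\quad\text{on }\Z^d.
\end{equation}
Put $\uv=\lfloor(v-Ks^3)_+\rfloor$ and $D=\{h\ge C_3K\}$, with $C_3$ so large that $\uv\ge v/2$ on $\bar D$. Define
\begin{equation}\label{e.Z}
b(x)=N_x(\uv),\qquad Z(x)=b(x)-2dI_x(\uv)-\lambda(b(x)).
\end{equation}
The field $Z$ depends on deterministic portions of the stacks. Our target precision is
\[
\err=\begin{cases}R^{7/16}s+R,&d=1,\\ s^{7/8},&d=2.\end{cases}
\]

\begin{prop}\label{p.lin}
The field $Z$ is centered, and $\sum\beta Z$ is $C(\sum\beta^2U)^{1/2}$-subgaussian for deterministic $\beta$. Let $\chi$ be a random function such that, w.o.p.,
\[
|(\Delta-V)\chi-Z|\lesssim\err\ \text{ on }D,\qquad|\chi|\lesssim K^4\ \text{ on }\partial D.
\]
Then w.o.p.\ $|u-v-\chi|\lesssim s^2\err$ on $D$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of run.} First fire each site $x$ exactly $\uv(x)$ times, which takes a deterministic time $T_0$. By \eqref{e.dec}, $Z(x)=\bL_x(b(x))+M_{T_0}(x)$, so Lemma~\ref{l.conc} gives the first assertion.

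Continue with legal firings. Stop at the first time $T$ at which none is left, or $f_t>\uv+3Ks^3$ somewhere, or $t=T_0+n^3$. On the event that \eqref{e.apriori} holds and $\tau\le n^3$, Lemma~\ref{l.lap} gives $f_t\le u$ for $t\le T$, and then $f_T=u$. We work on this event.

Put $\phi=u-v$. By \eqref{e.dec} and Lemma~\ref{l.lattice},
\begin{equation}\label{e.phi}
\Delta\phi(x)=\Lambda_x(N_x(u))+M_T(x)-\kappa\sqrt{Pv(x)}+O(s^{1/2}).
\end{equation}
Since $f_T\le CU$, Lemmas~\ref{l.dec}(iii) and~\ref{l.conc} give $|\Delta\phi|\lesssim s^2$ on $B_{3R}$ w.o.p. Now \eqref{e.grad} with $r=\sqrt{Ks}$ yields
\begin{equation}\label{e.gradphi}
|\phi(x)-\phi(y)|\lesssim K^{1/2}s^{5/2}\qquad(x\in B_R,\ y\sim x).
\end{equation}
On $D$, Taylor's formula and \eqref{e.apriori} give $\lambda(N_x(u))=\kappa\sqrt{Pv}+VP\phi+O(K^2)$. Also $V|P\phi-\phi|\le V|\Delta\phi|\lesssim1$. Thus \eqref{e.phi} becomes
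\begin{equation}\label{e.lin}
|(\Delta-V)\phi-Z-\zeta|\lesssim K^2+s^{1/2}\lesssim\err\quad\text{on }D,
\end{equation}
where
\[
\zeta(x)=\one_D(x)\big(\bL_x(N_x(u))-\bL_x(b(x))+M_T(x)-M_{T_0}(x)\big).
\]

\emph{Step 2: $\zeta$ is small on average.} Fix $x\in\bar D$ and write $s=s(x)$. We claim that for deterministic $\beta$ supported in $D\cap B(x,s/7)$, with $|\beta|\le1$, w.o.p.
\begin{equation}\label{e.avg}
s^{-d}\Big|\sum_y\beta(y)\zeta(y)\Big|\lesssim\err(x).
\end{equation}
We may assume $\beta\ge0$. By Lemma~\ref{l.conc}, the martingale part of $\zeta$ contributes $\lesssim K^{1/2}s^{(3-d)/2}$ to the left side.

For the rest, cover the support of $\beta$ by $O((s/\ell)^d)$ disjoint cubes $Q$ of side $\ell=\lceil s^{3/8}\rceil$. For integers $|j|\le CKs^3$ put $b_j(y)=\max(b(y),N_y(v)+j)$. On the support of $\beta$ we have $b\ge cs^4$ and $0\le b_j-b\le CKs^3$. By Lemma~\ref{l.dec}, the variables $\bL_y(b_j(y))-\bL_y(b(y))$ are $CK^{1/2}s^{3/2}$-subgaussian, have variance at most $CK^{3/2}s^{5/2}$, and are independent within each coset of $3\Z^d$. Truncate them at $K^{1/2}s^{3/2}\log n$ and apply Bernstein's inequality. W.o.p., for all $Q$ and $j$,
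\begin{equation}\label{e.bern}
\Big|\sum_{y\in Q}\beta(y)\big(\bL_y(b_j(y))-\bL_y(b(y))\big)\Big|\lesssim\ell^{d/2}K^{3/4}s^{5/4}+K^{1/2}s^{3/2}.
\end{equation}

By \eqref{e.apriori} and \eqref{e.gradphi}, for each $Q$ there are integers $i<j$ in the above range such that $j-i\lesssim\ell K^{1/2}s^{5/2}$ and $b_i(y)\le N_y(u)\le b_j(y)$ on $Q$. Monotonicity of $\Lambda_y$ and $\lambda$ gives, for $y\in Q\cap D$,
\[
\bL_y(b_i(y))-e_y\le\bL_y(N_y(u))\le\bL_y(b_j(y))+e_y,
\]
where $e_y=\lambda(b_j(y))-\lambda(b_i(y))\lesssim\ell K^{1/2}s^{1/2}$. Together with \eqref{e.bern}, this shows that the left side of \eqref{e.avg} is
\[
\lesssim K^{1/2}s^{(3-d)/2}+\ell K^{1/2}s^{1/2}+\ell^{-d/2}K^{3/4}s^{5/4}+\ell^{-d}K^{1/2}s^{3/2}.
\]
For $d=2$ we have $K\lesssim1$, and this is $\lesssim s^{7/8}$. For $d=1$ we have $K\lesssim R^{1/2}$, and it is $\lesssim R^{3/8}s^{17/16}+R^{1/4}s^{9/8}\lesssim R^{7/16}s$. This proves \eqref{e.avg}.

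\emph{Step 3: maximum principle.} As $|\Gamma_s|\lesssim s^{2-d}$ and $|\mu_s|\le Cs^{-d}$, \eqref{e.avg} gives $|\Gamma\zeta|\lesssim s^2\err$ and $|\mu\zeta|\lesssim\err$ on $\bar D$. Put $\phi'=\phi+\Gamma\zeta-\chi$. By \eqref{e.inv}, \eqref{e.lin} and $V\le Cs^{-2}$,
\[
|(\Delta-V)\phi'|\lesssim\err\ \text{ on }D,\qquad|\phi'|\lesssim s^2\err\ \text{ on }\partial D.
\]
Let $\Psi=\psi_{23/8}$ if $d=2$, and $\Psi=R^{7/16}\psi_{3-1/\log R}+R\psi_2$ if $d=1$. By Lemma~\ref{l.psi}, $\Psi\asymp s^2\err$ on $\bar D$ and $(V-\Delta)\Psi\ge c\err/\log R$ on $D$. The maximum principle for $V-\Delta$ gives $|\phi'|\lesssim\Psi$, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{t.shape} (Limit shape)}\label{s.shape}

We choose the constants so that each of the finitely many exceptional events below has probability $O(n^{-\gamma-1})$.

\subsection{Inner bound}

We prove the bounds on $\rin$, together with the estimate
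\begin{equation}\label{e.out}
u\le(C\log n)^4\quad\text{outside }B_{R+C\log n}.
\end{equation}
For $d\ge3$, apply Proposition~\ref{p.bar}(i) with $L=C\sqrt{\log n}$ and $s_0=C_1L^{2/3}$. Since $v\asymp h^4\omega$, we get $u>0$ where $h\ge Cs_0$, and $u\le Cs_0^4$ outside $B_R$. This proves part iii and \eqref{e.out}.

Now let $d=2$, and use the notation of Section~\ref{s.lin}. Let $G_V$ be the Green function of $V-\Delta$ on $D$, with zero boundary values.

\begin{lemma}\label{l.GV}
If $x\in D$ and $s(x)\le R/4$, then $\sum_{y\in D}G_V(x,y)^2U(y)\le Cs(x)^6\log n$.
\end{lemma}

\begin{proof}
On $D$ we have $V+R^{-2}\ge cs^{-2}$ and $(V-\Delta)\psi_2\ge c$. Also $\Gamma_s\ge-C$ and $|\mu_s|\le Cs^{-2}$. So for large $C'$, the function $\Gamma_{s(y)}(\cdot-y)+C'(1+R^{-2}\psi_2)$ is nonnegative, and its image under $V-\Delta$ is at least $\one_y$ on $D$. The maximum principle gives
\begin{equation}\label{e.GV1}
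G_V(\cdot,y)\le\Gamma_{s(y)}(\cdot-y)+C.
\end{equation}
Let $\psi=\psi_{3-1/\log R}$, so that $\psi\asymp s^3$ and $(V-\Delta)\psi\ge cs/\log R$ on $D$. Just outside $B(y,s(y)/8)$, \eqref{e.GV1} gives $G_V(\cdot,y)\le C\psi/s(y)^3$. Two more applications of the maximum principle yield
\begin{equation}\label{e.GV2}
G_V(x,y)\le C\frac{s(x)^3}{s(y)^3}\ \text{ if }|x-y|>\frac{s(y)}8,\qquad\sum_yG_V(x,y)s(y)\le Cs(x)^3\log R.
\end{equation}

We split the sum in the lemma into three parts. By \eqref{e.GV1}, the sites with $|x-y|\le s(y)/8$ contribute at most $Cs(x)^6$. By \eqref{e.GV2}, the sites of $B_{R/2}$ contribute at most $C(s(x)/R)^6R^4\sum_{B_{R/2}}\omega\le Cs(x)^6$. At all other sites $\omega\le C$, so they contribute at most $Cs(x)^3\sum_yG_V(x,y)s(y)\le Cs(x)^6\log R$.
\end{proof}

Apply Proposition~\ref{p.lin} to $\chi=-\sum_yG_V(\cdot,y)Z(y)$. By Lemma~\ref{l.GV} and a union bound, at all $x\in D$ with $s\le R/4$,
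\[
|u-w_R|\le Cs^3\log n+s^{23/8}\log^{C_4}n,
\]
for some constant $C_4$. Take $H=(\log n)^{8C_4+5}$ and $r=R-H/2$. On the boundary of $\{|x|>r\}$ we then have $|u-w_R|\le CH^3\log n$. By Lemma~\ref{l.profile}, $\partial_\rho w_\rho(x)\ge c(\rho-|x|)^3$ for $\rho/2\le|x|\le\rho$. Hence $w_{\rho_-}\le u\le w_{\rho_+}$ on that boundary, where $\rho_\pm=R\pm C'\log n$ and $C'$ is a large constant.

Now apply Proposition~\ref{p.bar}(ii) with $L=C\sqrt{\log n}$ and $s_0=2C'\log n$. This is allowed because $\Sigma(L,H)=O(\sqrt{\log n}\,(\log\log n)^2)$. We obtain \eqref{e.out}, and $u>0$ for $r<|x|\le R-C\log n$. On $B_r$ we have $u>0$ by \eqref{e.apriori}.

\subsection{Outer bound}

By Lemma~\ref{l.tau} only sites of $B_{n^3}$ fire. Starting from \eqref{e.out}, apply Lemma~\ref{l.ext}(i) and domination with $\ell=C\log n$ and $k=(\log n)^{3/4}$. Except with probability $n^Ce^{-c(\log n)^{3/2}}$, we get $u\le\log^3n$ outside $B_{R'}$, where $R'=R+C\log n$.

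Choose $r=r_j\in[C'\log n,3C'\log n]$ from Proposition~\ref{p.exp}, with $C'\ge1$. Suppose that some $x$ with $|x|>R'+10dr$ fires. It is joined to the origin by a path of sites that fire. Following this path from $x$ until its $\ell^\infty$ diameter is $r$, we find a cube of side $r$ that $u$ crosses. The corresponding translate of $\bar D_r$ lies outside $B_{R'}$, so $u\le r^3$ on it. By domination and a union bound over cubes, this has probability at most $n^Ce^{-cr}$. Taking $C'$ large completes the proof of part i.

\subsection{Lower bound on the fluctuations}

Let $k=\lfloor\log R/(4\log2d)\rfloor$. For integers $r\in[R/2,2R]$ and $0\le j\le r/2$ put
\[
z_j=\big(\lfloor\sqrt{r^2-j^2}\rfloor,j,0,\dots,0\big)\in B_r.
\]
Call $j$ \emph{good} if $X^y_1=Y^y_1=e_1$ at each of the sites $y=z_j+ie_1$, $0\le i<k$. For fixed $r$ these events are independent, and each has probability $p^{2k}\ge R^{-1/2}$. So with probability at least $1-2Re^{-c\sqrt R}$, every $r$ has a good $j$.

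Take $r=\lceil\rin\rceil-1$, which lies in $[R/2,2R]$ by part i, and a good $j$ for it. The site $z_j$ fires, and its first pair travels intact to $z_j+e_1$, which therefore fires too. By induction $z_j+ke_1$ fires. Hence $\rout\ge r+(k-1)/2$, which proves part ii.\qed

\section{Proof of Theorem \ref{t.clt} (Gaussian fluctuations)}\label{s.clt}

Let $d=1$ and $c_*=1/(72\pi)$, so that $w_R=c_*h^4$. We keep the notation of Section~\ref{s.lin}. On $\bar D$ we have $s=h$.

\subsection{A linear approximation of the odometer}

The function $F$ is $C^2$ and solves $F''=6(1-|\xi|)^{-2}F$. The Wronskian of $F(\xi)$ and $F(-\xi)$ is $6$. Therefore $\cG_R(x,y)=R\,\cG(x/R,y/R)$ satisfies $\partial_x^2\cG_R=6h^{-2}\cG_R-\delta_y$ on $(-R,R)$. Integrate this identity against the tent function of height one on $[x-1,x+1]$. Since $V=6h^{-2}(1+O(1/h))$ on $D$, and $|F'|\le CF/(1-|\xi|)$, we get
\[
(\Delta-V)\cG_R(\cdot,y)(x)=-\one_y(x)+O\big(\cG_R(x,y)s(x)^{-3}\big)\qquad(x,y\in D).
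\]
Moreover $F\asymp(1-\xi)^3(1+\xi)^{-2}$, which implies
\begin{equation}\label{e.GR}
\cG_R(x,y)s(y)^2\le Cs(x)^3,\qquad F(\pm y/R)s(y)^2\le CR^2\qquad(x,y\in\bar D).
\end{equation}

Put
\[
\chi(x)=-\sum_{y\in D}\cG_R(x,y)Z(y),\qquad\Theta_\pm=-\frac1{24c_*R^2}\sum_{y\in D}F(\mp y/R)Z(y).
\]
By \eqref{e.GR} and the subgaussian bound in Proposition~\ref{p.lin}, w.o.p.
\[
|\chi|\lesssim R^{1/2}s^3\ \text{ on }\bar D,\qquad|(\Delta-V)\chi-Z|\lesssim R^{1/2}\ \text{ on }D,\qquad|\Theta_\pm|\lesssim R^{1/2}.
\]
So Proposition~\ref{p.lin} applies to $\chi$. With Lemma~\ref{l.lattice}, it shows that w.o.p.
\begin{equation}\label{e.approx}
|u-w_R-\chi|\lesssim R^{7/16}s^3+Rs^2\quad\text{on }D.
\end{equation}

\subsection{The Gaussian limit}

Let $J_y^\pm=\frac12\sum_{k\le\uv(y)}(X^y_k\pm Y^y_k)$. From \eqref{e.Z} and $2\min(O,W)=O+W-|O-W|$,
\[
Z(y)=J^+_{y+1}-J^+_{y-1}+|J^-_{y-1}-J^-_{y+1}|-\E|J^-_{y-1}-J^-_{y+1}|.
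\]
The variables $\hat Z(y)=Z(y)/\sqrt{w_R(y)}$, $y\in D$, are centered, $2$-dependent and $C$-subgaussian. When $y/R$ stays in a compact subset of $(-1,1)$, the nearby variables $J^\pm$, divided by $\sqrt{w_R(y)}$, converge with all moments to independent $N(0,\frac12)$ variables.

We compute the limit of $\sum_k\operatorname{Cov}(\hat Z(y),\hat Z(y+k))$. The $J^+$ terms contribute $1-2\cdot\frac12=0$. For standard normals $\mathcal N,\mathcal N'$ with correlation $-\frac12$ we have $\E|\mathcal N\mathcal N'|=\frac{\sqrt3}\pi+\frac16$. So the limit is
\[
\Big(1-\frac2\pi\Big)+2\Big(\frac{\sqrt3}{\pi}+\frac16-\frac2\pi\Big)=\sigma^2.
\]
Row sums of a centered $2$-dependent array with bounded fourth moments are asymptotically normal whenever their variance divided by the row length converges \cite{Be}. Consequently, if $\beta_n$ are uniformly bounded functions that converge locally uniformly on $(-1,1)$ to a continuous $\beta$, then
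\begin{equation}\label{e.clt}
R^{-1/2}\sum_{y\in D}\beta_n(y/R)\hat Z(y)\ \xrightarrow{\ d\ }\ \sigma\int_{-1}^1\beta\,dB,
\end{equation}
and the variances converge. By linearity this holds jointly for finitely many such sequences.

We have
\[
R^{-7/2}\chi(x)=-\sqrt{c_*}\,R^{-1/2}\sum_{y\in D}\cG(x/R,y/R)(1-|y|/R)^2\hat Z(y),
\]
and the weights are bounded by \eqref{e.GR}. The error in \eqref{e.approx} is $\lesssim R^{7/2-1/16}$. The exceptional event contributes nothing to the limiting first and second moments, since $u\le\tau$ and $\chi$ have polynomially bounded fourth moments. This proves part i.

Direct integration gives
\[
\int_{-1}^1F(\xi)^2(1-|\xi|)^4d\xi=\frac{16}{11},\qquad\int_{-1}^1F(\xi)F(-\xi)(1-|\xi|)^4d\xi=\frac4{11}.
\]
As $1/(24^2c_*)=\pi/8$, \eqref{e.clt} shows that $R^{-1/2}(\Theta_+,\Theta_-)$ has the limit stated in part ii. By symmetry, it remains to prove that w.o.p.
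\begin{equation}\label{e.goal}
R^+=R+\Theta_++O(R^{0.45}).
\end{equation}

\subsection{Location of the rightmost particle}

Let $r=\lfloor R-R^{3/4}\rfloor$ and $s=s(r)=R-r$. The terms with $y\le r$ in $\chi(r)$ and in $4c_*s^3\Theta_+$ are identical. There are at most $s$ other terms, so \eqref{e.GR} gives $|\chi(r)-4c_*s^3\Theta_+|\lesssim s^{7/2}$ w.o.p. Combining this with \eqref{e.approx} and $|\Theta_+|\lesssim R^{1/2}$, we obtain
\[
|u(r)-c_*(s+\Theta_+)^4|\lesssim R^{7/16}s^3.
\]
Put $s_0=R^{0.45}$, $j=\lfloor\Theta_+\rfloor$ and $\rho_\pm=R+j\pm s_0/2$. Since $7/16<0.45$, we have $w_{\rho_-}(r)\le u(r)\le w_{\rho_+}(r)$.

Apply Proposition~\ref{p.bar}(ii) with $H=2R^{3/4}$ and $L=\log n$, noting that $\Sigma(L,H)\lesssim R^{3/8}$. A union bound over the integers $|j|\le R^{0.6}$ allows for the randomness of $j$. Let $x_0=\lfloor\rho_--C's_0\rfloor$ with $C'$ large. Then w.o.p.
\[
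u(x_0)\ge s_0^4,\qquad u(x)\le Cs_0^4\ \text{ for all }x\ge x_0.
\]
By Lemma~\ref{l.ext}(ii), applied at all sites of $B_{n^3}$, and by domination, w.o.p.\ $u(x)=0$ for $x\ge x_0+Cs_0$. This is the upper bound in \eqref{e.goal}.

For the lower bound let $J_x=\frac12\sum_{k\le u(x)}(X^x_k+Y^x_k)$. Hoeffding's inequality, with a union bound over sites and values of $u(x)$ up to $n^3$, gives $|J_x|\lesssim\sqrt{u(x)}$ for all $x$ w.o.p. The number of particles that end to the right of $x\ge0$ is $u(x)-u(x+1)+J_x+J_{x+1}$. If $R^+\le x_0$, this number vanishes for every $x\ge x_0$. Summing over these $x$ would give
\[
s_0^4\le u(x_0)\le2\sum_{x\ge x_0}|J_x|\lesssim s_0^3,
\]
which is false for large $n$. Hence $R^+>x_0$, and \eqref{e.goal} follows.\qed

\section{Open Questions}\label{s.open}

\subsection{Inner and outer radii}
For $d\ge3$, Theorem~\ref{t.shape} shows that $(\rout-R)/\log n$ lies between two positive constants. Does it converge? What is the true order of $R-\rin$? We do not claim that the exponent $1/3$ in part iii is optimal.

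\subsection{Fluctuations in higher dimensions}
For $d=2$, Proposition~\ref{p.lin} approximates $u-v$ by the Green function of $V-\Delta$ applied to a finitely dependent noise. In which higher dimensions does such an approximation describe the leading fluctuations of $u$, after averaging against a test function?

\appendix
\section{Appendix}\label{s.app}

\subsection{Proof of Lemma \ref{l.profile}}

Fix $r_0\in(0,1)$. The continuous functions on $[r_0,1)$ that are comparable to $(1-r)^4$ form a complete metric space under the distance $\sup|\log(f_1/f_2)|$. The map
\[
\mathcal Tf(r)=\kappa\int_r^1t^{1-d}\int_t^1z^{d-1}\sqrt{f(z)}\,dz\,dt
\]
preserves this space and contracts distances by a factor $\frac12$. Its fixed points for different $r_0$ are consistent. They define $w_1$ on $(0,1)$, with
\[
w_1''+\frac{d-1}{r}w_1'=\kappa\sqrt{w_1}.
\]
The bounds on $w_1$ and $w_1'$ follow from the fixed point formula, and those on higher derivatives follow by differentiating the equation. In particular, the extension of $w_1$ by zero is $C^{3,1}$ across $r=1$. As $w_1'\le0$, we have $w_1''\ge\kappa\sqrt{w_1}$. Multiplying by $-2w_1'$ and integrating over $[r,1]$ gives $(w_1')^2\ge\frac43\kappa w_1^{3/2}$.

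The flux $j(r)=-r^{d-1}w_1'(r)=\kappa\int_r^1z^{d-1}\sqrt{w_1}\,dz$ is decreasing. So $w_1(z)\le j(r)\int_z^1t^{1-d}dt$ for $z\ge r$, and therefore $j(r)\le C\sqrt{j(r)}$. Thus $j(0+)$ is finite and positive. This gives the point mass at the origin, and also
\begin{equation}\label{e.origin}
-w_1'(r)\asymp r^{1-d},\qquad w_1(r)\asymp\int_r^1t^{1-d}dt\qquad(0<r\le\tfrac12).
\end{equation}

If $f$ is the difference of two solutions with the same point mass, then $\Delta_{\R^d}f$ is integrable and has the sign of $f$. By Kato's inequality $|f|$ is subharmonic. It has compact support, so it vanishes.\qed

\subsection{Proof of Lemma \ref{l.lattice}}

Put $\nu=\mathfrak m\rho^{d+2}$, and call $\Delta f+\nu\one_0-\kappa\sqrt{Pf}$ the \emph{defect} of $f$. For $|x|\ge\rho/5$ the function $w_\rho$ has bounded fourth derivatives, and $|Pw_\rho-w_\rho|\le C(1+\sqrt{w_\rho})$. So its defect there is $O(1)$. We correct it near the origin in two steps.

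\emph{First step.} If $d=1$, let $v_0=w_\rho$. The explicit formula shows that its defect $e$ satisfies $|e|\le C+C\rho\one_0$.

If $d\ge2$, write $w_\rho=\nu g+q$, so that $q'(r)=\kappa r^{1-d}\int_0^rz^{d-1}\sqrt{w_\rho}\,dz$. By \eqref{e.origin} and the equation, for $r\le\rho/2$ we have $|w_\rho^{(k)}|\le Cr^{-k}w_\rho$ for $k\le2$. Hence $|q^{(k)}|\le Cr^{2-k}\sqrt{w_\rho}$ for $1\le k\le4$. Define
\[
v_0(x)=w_\rho(x)+\nu\,\eta(x/\rho)(G-g)(x)\quad(x\ne0),\qquad v_0(0)=\nu G(0)+q(1).
\]
By \eqref{e.green}, $v_0=w_\rho(1+O(|x|^{-2}))$ for $x\ne0$. Thus $v_0\asymp\rho^4\omega$ on $B_{\rho/2}$, except possibly at bounded $|x|$. It holds there too. For $d=2$ the correction is $O(\rho^4)$ while $w_\rho\asymp\rho^4\log\rho$. For $d\ge3$ we have $G>0$ and $|q|\le C(\rho^4+\rho^2\sqrt\nu)=o(\nu)$.

For $|x|\le\rho/20-1$ we have $v_0=\nu G+q$ at $x$ and its neighbors, with $q(0)$ read as $q(1)$. The bounds on $q$ then give
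\begin{equation}\label{e.defect}
|e(x)|\le C\rho^2\sqrt{\omega(x)}\,(1+|x|)^{-2},
\end{equation}
where $e$ is the defect of $v_0$. Since $\Delta(G-g)=O(|x|^{-d-2})$, \eqref{e.grad} shows that the first differences of $G-g$ are $O(|x|^{-d-1})$. So where $\eta$ varies, the cutoff term has Laplacian $O(\nu\rho^{-d-2})=O(1)$. Hence \eqref{e.defect} holds on all of $B_{\rho/2}$.

\emph{Second step.} In every dimension, let $e'=e\one_{B_{\rho/4}}$, $z=\Gamma_\rho*e'$ and $v=v_0+z$. Then $z$ is supported in $B_{3\rho/8}$, and $\Delta z=-e'+\mu_\rho*e'$. Summing the bounds on $e$ gives
\[
|\mu_\rho*e'|\le C\log^3\rho,\qquad|z|\le C\rho^2\sqrt\omega\,\log^3\rho,
\]
where the logarithms are needed only for $d=2$. For $d\ge3$ we used here that
\[
\sum_y(1+|x-y|)^{2-d}(1+|y|)^{-1-d/2}\le C(1+|x|)^{1-d/2}.
\]
Consequently $|\sqrt{Pv}-\sqrt{Pv_0}|\le C\log^3\rho$. The defect of $v$ is therefore $O(\log^3\rho)$ on $B_{\rho/2}$ and $O(1)$ elsewhere. The remaining assertions follow from the bounds on $v_0$ and $z$.\qed

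\subsection{Proof of Lemma \ref{l.psi}}

Let $\Pi(x)=c_1\rho^a(2-|x|^2/\rho^2)_+$ and $\psi_a=\min(w_\rho^{a/4},\Pi)$. Choose $c_1$ so small that $\Pi<w_\rho^{a/4}$ on $B_{3\rho/4}$. Then $\psi_a\asymp h^a$, and in particular $\Delta\psi_a\le C$ where $h\le2$.

Consider a site with $h>2$. If $\psi_a=\Pi$ there, then $\Delta\psi_a\le\Delta\Pi=-2dc_1\rho^{a-2}$, which suffices. Otherwise $|x|>3\rho/4$, and
\[
\Delta\psi_a\le\Delta w_\rho^{a/4}=\Delta_{\R^d}w_\rho^{a/4}+O(h^{a-3}).
\]
The equation for $w_\rho$ and the bound $|\nabla w_\rho|^2\ge\frac43\kappa w_\rho^{3/2}$ give
\[
\Delta_{\R^d}w_\rho^{a/4}\le\frac a4\Big(1-\frac43\Big(1-\frac a4\Big)\Big)\kappa w_\rho^{a/4-1/2}=\frac{a(a-1)}6\cdot\frac\kappa2w_\rho^{a/4-1/2}.
\]
Here $\frac\kappa2w_\rho^{a/4-1/2}\asymp h^{a-2}$, and both $V\psi_a$ and $VP\psi_a$ differ from it by $O(h^{a-3})$. Since $1-a(a-1)/6=(3-a)(a+2)/6$, the lemma follows.\qed

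\begin{thebibliography}{99}

\bibitem{AG} A.~Asselah and A.~Gaudilli\`ere. Sublogarithmic fluctuations for internal DLA. \emph{Ann. Probab.} 41 (2013), 1160--1179.

\bibitem{BKU} D.~Beck-Tiefenbach, R.~Kaiser and J.~\"Uberbacher. Limit shape of single-source stochastic sandpiles with $p$-topplings on $\Z$. arXiv:2605.10361, 2026.

\bibitem{Be} K.~N. Berk. A central limit theorem for $m$-dependent random variables with unbounded $m$. \emph{Ann. Probab.} 1 (1973), 352--354.

\bibitem{BL} B.~Bond and L.~Levine. Abelian networks I. Foundations and examples. \emph{SIAM J. Discrete Math.} 30 (2016), 856--874.

\bibitem{Br} A.~Brandt. Estimates for difference quotients of solutions of Poisson type difference equations. \emph{Math. Comp.} 20 (1966), 473--499.

\bibitem{CGHL} E.~Candellero, S.~Ganguly, C.~Hoffman and L.~Levine. Oil and water: a two-type internal aggregation model. \emph{Ann. Probab.} 45 (2017), 4019--4070. Statement numbers refer to the August 2014 version, arXiv:1408.0776.

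\bibitem{CST} E.~Candellero, A.~Stauffer and L.~Taggi. Abelian oil and water dynamics does not have an absorbing-state phase transition. \emph{Trans. Amer. Math. Soc.} 374 (2021), 2733--2752.

\bibitem{Ev} L.~C. Evans. The perturbed test function method for viscosity solutions of nonlinear PDE. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989), 359--375.

\bibitem{JLS} D.~Jerison, L.~Levine and S.~Sheffield. Logarithmic fluctuations for internal DLA. \emph{J. Amer. Math. Soc.} 25 (2012), 271--301.

\bibitem{LBG} G.~F. Lawler, M.~Bramson and D.~Griffeath. Internal diffusion limited aggregation. \emph{Ann. Probab.} 20 (1992), 2117--2140.

\bibitem{LL} G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\end{thebibliography}

\end{document}
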